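# Bounded positive densities are Jacobians, and Hardy space functions are sums of two Jacobians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a measurable density of mean one on a bounded Lipschitz domain, bounded away from zero and infinity. We prove that $f$ is the Jacobian of a homeomorphism that fixes the boundary and lies, with its inverse, in $W^{1,q}$ for every $q<\infty$. Both maps have modulus of continuity $t\log^C(1/t)$, which is optimal up to the value of $C$. This disproves a conjecture of Dymond and Kaluža on separated nets. We also prove that every function in $\mathcal H^1(\mathbb R^n)$, or in $L^p(\mathbb R^n)$ with $1<p<\infty$, is a sum of two Jacobians with the natural Sobolev regularity. The number two is optimal.

## 1. Introduction

Throughout, $n\ge2$ and $Ju=\det\nabla u$. Null Lagrangians such as $Ju$ are weakly continuous and have improved integrability [Mü, CLMS]. Kałamajska, Krömer and Kružík [KKK] studied how far these properties persist up to the boundary. We address the converse question behind this theory: which functions are Jacobians?

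### Positive densities

Consider the problem
$$Ju=f\ \text{ in }D,\qquad u=\mathrm{id}\ \text{ on }\partial D,\qquad\text{where }\inf f>0,\quad \int_Df=|D|. \tag{1}$$
For smooth and Hölder data it was solved by Moser [Mo] and Dacorogna–Moser [DM]. Ye [Ye] asked about Sobolev solutions for $L^p$ data. For rough $f$, the following was known.

* If $\Lambda^{-1}\le f\le\Lambda$, then $f$ is realized, in the sense of measures, by a Hölder homeomorphism with exponent depending on $\Lambda$ (Rivière–Ye [RY], McMullen [Mc]).
* There need not be a bi-Lipschitz solution [BK, Mc]. Dymond and Kaluža [DK] also excluded the modulus $t\log^{\alpha_0}(1/t)$ for $u^{\pm1}$, for some $\alpha_0(n)>0$.
* Without the pointwise boundary condition, optimal transport on convex domains gives $W^{1,q}_{\rm loc}$ solutions if $f$ is continuous or sufficiently close to a constant [Ca]. For general $\Lambda$ it gives $W^{1,1+\varepsilon}_{\rm loc}$ [DFS, Sc], and necessarily $\varepsilon\to0$ as $\Lambda\to\infty$ [Wa].
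* For $q<n$ there are pointwise $W^{1,q}$ solutions [KRW]. They need not satisfy the change of variables formula.
* On a ball, for generic $f\in L^p$ with $n\le p<\infty$, there is no $W^{1,q}$ solution with $q>p$ (Guerra–Koch–Lindberg [GKL]).

Fischer and Kneuss [FK] record as open, for every $p\le\infty$, whether (1) with $L^p$ data has a weak solution in any Sobolev space.

**Theorem A.** *Let $D\subset\mathbb R^n$ be a bounded connected Lipschitz domain. There is $C=C(D)$ such that the following holds for every $f$ as in (1).*

*(a) If $\Lambda^{-1}\le f\le\Lambda$ with $\Lambda\ge2$, then (1) is solved by a homeomorphism $u$ of $\overline D$ with*
$$\|\nabla u\|_{L^q(D)}+\|\nabla(u^{-1})\|_{L^q(D)}\le(q\Lambda)^C\qquad\text{for all }1\le q<\infty .$$

*(b) If $f\in L^p(D)$ with $nC<p<\infty$, then (1) is solved by a homeomorphism with $u,u^{-1}\in W^{1,p/C}$.*

In (a), Morrey's inequality with $q\approx\log(1/t)$ shows that $u^{\pm1}$ has modulus of continuity $O(t\log^C(1/t))$. By [DK], both this modulus and the polynomial growth in $q$ are optimal up to the value of $C$. By [GKL], the linear dependence on $p$ in (b) is optimal. We do not find the best $C$. In particular, whether (b) holds with $W^{1,p}$, as asked in [GKL], remains open.

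A *separated net* is a uniformly discrete set within bounded distance of every point of $\mathbb R^n$.

**Corollary B.** *There is $C=C(n)$ with the following property. For every separated net $X\subset\mathbb R^n$ there are a bijection $F:X\to\mathbb Z^n$ and a constant $K$ such that both $G=F$ and $G=F^{-1}$ satisfy*
$$|G(x)-G(y)|\le K|x-y|\log^C\frac{4R}{|x-y|}\qquad(x\ne y,\ \ |x|,|y|\le R). \tag{2}$$

McMullen [Mc] proved a Hölder version. Dymond and Kaluža [DK] conjectured that the corresponding statement fails for every modulus asymptotically smaller than all Hölder moduli. Corollary B disproves this.

### Data of arbitrary sign

Let $\mathcal H^1$ be the real Hardy space, and put $\mathcal H^p=L^p$ for $p>1$. Every $f\in\mathcal H^p(\mathbb R^n)$ is an *infinite* sum of Jacobians of $\dot W^{1,np}$ maps. This is due to Coifman, Lions, Meyer and Semmes [CLMS] for $p=1$ and to Hytönen [Hy] for $p>1$. Whether one Jacobian suffices was asked in [CLMS] and conjectured by Iwaniec [Iw]. Suragan [Su] recently disproved this for all $n$ and $p$. We determine the number needed.

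**Theorem C.** *Let $1\le p<\infty$. For every $f\in\mathcal H^p(\mathbb R^n)$ there are $u,v\in\dot W^{1,np}(\mathbb R^n;\mathbb R^n)$ with*
$$f=Ju+Jv,\qquad \|\nabla u\|_{np}^n+\|\nabla v\|_{np}^n\le C(n,p)\|f\|_{\mathcal H^p}.$$

### Method

Write $z=(x,t)\in\mathbb R^{n-1}\times\mathbb R$. The map $(x,\int^tf)$ has Jacobian $f$, but no regularity in $x$. We first *stir* $f$ by maps that preserve each horizontal hyperplane, are almost isometric on it, and vary rapidly in $t$. Outside an exceptional set, the stirred density is close to $\partial_tU$ for a Lipschitz function $U$.

Each further stirring halves the exceptional set. Stirrings have triangular derivatives, so their costs add instead of multiplying. Polynomial cost therefore buys an exponentially small exceptional set.

Theorem C is proved in Section 6, which depends only on Section 2.

## 2. Preliminaries

Unless stated otherwise, $c,C>0$ and the constants in $O(\cdot)$ depend only on $n$. So do the thresholds meant by "small" and "large". Functions are Borel, pointwise relations hold almost everywhere, and matrices carry the operator norm.

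For an open set $\Omega$ of finite measure put $\delta_\Omega=\operatorname{dist}(\cdot,\mathbb R^n\setminus\Omega)$. Fix a Whitney decomposition of $\Omega$ into dyadic cubes $Q$ of side $\ell_Q$, with $\ell_Q\le\delta_\Omega\le C\ell_Q$ on $4Q$. Each $4Q$ meets at most $C$ of the cubes $4Q'$.

We use three standard facts. In (F2) and (F3), $T$ is a bounded convex domain, and the constants also depend on the ratio of its diameter to its inradius.

**(F1)** For Lipschitz $w$, the rows of $\operatorname{cof}\nabla w$ are divergence free, and $\int_TJw$ depends only on $w|_{\partial T}$. If $u_k\rightharpoonup u$ in $W^{1,n}_{\rm loc}$, then $Ju_k\to Ju$ in distributions.

**(F2)** Let $\omega$ be a smooth probability density supported well inside $T$. For $h$ of integral zero and vanishing outside $T$, Bogovskiĭ's field
$$\mathcal Bh(z)=-\int\omega(y)(z-y)\int_1^\infty h(y+s(z-y))s^{n-1}\,ds\,dy$$
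has zero boundary values and satisfies
$$\operatorname{div}\mathcal Bh=h,\qquad \|\nabla\mathcal Bh\|_r\le Cr\|h\|_r\quad(2\le r<\infty),\qquad|\mathcal Bh|\le C\|h\|_\infty\delta_T .$$
The first bound holds because $\nabla\mathcal B$ is a Calderón–Zygmund operator [CM]. The second follows from the formula: by concavity, $\delta_T(z)\ge(1-1/s)\delta_T(y)$ on the support of the integrand.

**(F3)** (Lipschitz truncation, due to Acerbi and Fusco; see [DMS].) Let $\psi\in W^{1,r}_0(T)$, $r\ge2$ and $\lambda>0$. There is a $C\lambda$-Lipschitz function, vanishing outside $T$, that agrees with $\psi$ outside a set of measure at most $(C\|\nabla\psi\|_r/\lambda)^r$.

Now let $T$ be a unit cube or the simplex $\{0<z_1<\dots<z_n<1\}$. Each splits into $2^n$ congruent half-size copies of itself. Iterating gives the *dyadic cells* of $T$.

**Lemma 1.** *Let $\varepsilon$ be small. Suppose $|\nabla w-I|\le\varepsilon$ and $|h|\le\varepsilon$ on $T$, and $\int_Th=0$. Then there are $\psi$ vanishing on $\partial T$, with $|\nabla\psi|\le\varepsilon^{1/2}$, and disjoint dyadic cells of total measure at most $\exp(-\varepsilon^{-1/8})$, such that*
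$$Jw+h-J(w+\psi)$$
*vanishes outside these cells and has integral zero on each of them.*

*Proof.* Put $r=\varepsilon^{-1/8}$, $\varepsilon_0=\varepsilon$, $\varepsilon_{k+1}=\varepsilon_k^{4/3}$, $w_0=w$ and $h_0=h$. Suppose that $|\nabla w_k-I|\le2\varepsilon^{1/2}$, $|h_k|\le\varepsilon_k$ and $\int h_k=0$.

The operator $g\mapsto\operatorname{cof}\nabla w_k:\nabla\mathcal Bg$ acts on the mean-zero functions in $L^r$. It differs from the identity by at most $Cr\varepsilon^{1/2}\le1/2$ in norm. So $\operatorname{cof}\nabla w_k:\nabla\tilde\psi=h_k$ has a solution in $W_0^{1,r}$ with $\|\nabla\tilde\psi\|_r\le Cr\varepsilon_k$.

Let $\psi_k$ be its truncation at level $\varepsilon_k^{3/4}$. The exceptional set $Z_k$ satisfies
$$|Z_k|\le(Cr\varepsilon_k^{1/4})^r\le\varepsilon_k^{r/10}.$$
Put $w_{k+1}=w_k+\psi_k$ and $e_k=Jw_k+h_k-Jw_{k+1}$. Then $\int e_k=0$ and $|e_k|\le C\varepsilon_k^{3/2}+C\varepsilon_k^{3/4}1_{Z_k}$.

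Select the maximal dyadic cells in which $Z_k$ has density greater than $\varepsilon_k$. They cover almost all of $Z_k$ and have total measure at most $\varepsilon_k^{r/10-1}$. The density of $Z_k$ in each is at most $2^n\varepsilon_k$. Define $h_{k+1}$ by replacing $e_k$ with its mean on each selected cell. Then $|h_{k+1}|\le C\varepsilon_k^{3/2}\le\varepsilon_{k+1}$. Since $C\sum\varepsilon_k^{3/4}\le\varepsilon^{1/2}$, the induction continues.

For $\psi=\sum\psi_k$ we get $Jw+h-J(w+\psi)=\sum_k(e_k-h_{k+1})$. Take the maximal cells among all those selected. Their total measure is at most $\sum\varepsilon_k^{r/10-1}\le e^{-r}$. ∎

## 3. The stirring lemma

Let $\Omega$ be bounded and open. A bounded function $h$ is **$\sigma$-flat in $\Omega$** if it vanishes outside $\Omega$ and
$$\Big|\int_Rh\Big|\le\sigma\ell_Q^n$$
for every Whitney cube $Q$ and every axis-parallel box $R\subset4Q$. Integrating by parts once in each variable then gives, for smooth $\Phi$,
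$$\Big|\int_Rh\Phi\Big|\le C\sigma\ell_Q^n\sum_{a=0}^n\ell_Q^a\|\nabla^a\Phi\|_{L^\infty(R)}. \tag{3}$$

Fix a smooth probability density $\varrho$ supported in the unit ball, and define
$$S_\sigma^\Omega g=\int g\circ\tau_y\ \varrho(y)\,dy,\qquad\tau_y(z)=z+c\sigma\delta_\Omega(z)y .$$
The maps $\tau_y^{\pm1}$ have Jacobian $1+O(c\sigma)$ and move points of $4Q$ by $O(c\sigma\ell_Q)$. So we can fix $c$ small enough that
$$g-S^\Omega_\sigma g\ \text{ is $\sigma$-flat in $\Omega$ whenever }|g|\le1 . \tag{4}$$
Differentiating the kernel and using the chain rule give, respectively,
$$|\nabla S_\sigma^\Omega g|\le\frac{C\|g\|_\infty}{\sigma\delta_\Omega}\ \text{ in }\Omega,\qquad|\nabla S_\sigma^\Omega U-S_\sigma^\Omega\nabla U|\le\sigma S_\sigma^\Omega|\nabla U|. \tag{5}$$

For small $\theta$, a **$(\theta,N)$-stirring of $\Omega$** is a Lipschitz map $Y(x,t)=(x+\xi(x,t),t)$ with
$$|\xi|\le\theta\delta_\Omega,\qquad|\nabla_x\xi|\le\theta,\qquad|\partial_t\xi|\le N .$$
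It is a $C(1+N)$-bi-Lipschitz homeomorphism, equals the identity outside $\Omega$, and has $JY=1+O(\theta)$.

The derivatives of stirrings are block triangular. Hence, if $\sum\theta_j$ is small, a finite composition of $(\theta_j,N_j)$-stirrings of subsets of $\Omega$ is a
$$\Big(C\sum\theta_j,\ C\sum N_j\Big)\text{-stirring of }\Omega . \tag{6}$$

**Lemma 2.** *Let $0<\sigma\le\theta$ with $\theta$ small. Suppose that $|g|,|b|\le1$ on $\mathbb R^n$ and that $g-b$ is $\theta^{2n+1}$-flat in $\Omega$. Let $U$ be a Lipschitz function with*
$$|\nabla U-b\,e_n|\le\kappa\le1 .$$
*Then there are a $(C\theta,\sigma^{-C})$-stirring $Y$ of $\Omega$, an open set $\Omega'\subset\Omega$ with $|\Omega'|\le|\Omega|/2$, and a Lipschitz function $U'$, equal to $U$ outside $\Omega$, such that*
$$|\nabla U'-S^{\Omega'}_\sigma(g\circ Y)\,e_n|\le\kappa+C\theta .$$

*Proof.* Put $M=\lceil\sigma^{-2n-4}\rceil$ and $\eta=M^{-6n-1}$.

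**Step 1: horizontal averaging.** Let $\varphi_Q\in C_c^\infty(2Q)$ be rescalings of a fixed nonnegative cutoff, equal to one near $\overline Q$. Let $y_Q$ be independent random vectors with a fixed smooth density supported in the unit ball of $\mathbb R^{n-1}$. Define
$$\Psi(z)=z+\theta\sum_Q\ell_Q\varphi_Q(z)(y_Q,0),\qquad Pg=\mathbb E\,[g\circ\Psi]. \tag{7}$$
Since $|\nabla\Psi-I|\le C\theta$, we have $|\nabla PU-(Pb)e_n|\le\kappa+C\theta$.

For $z=(x,t)\in\Omega$ we can write $Pg(z)=\int\Gamma(z,x')g(x',t)\,dx'$. For $z$ near $\overline Q$, condition on all variables except $y_Q$. This shows that $\Gamma$ is smooth, is supported in $|x'-x|\le C\theta\delta_\Omega(z)$, and satisfies
$$|\nabla^a\Gamma|\le C(\theta\delta_\Omega(z))^{1-n-a}\qquad(0\le a\le n+1).$$
In particular,
$$|\nabla_xPg|\le C/(\theta\delta_\Omega). \tag{8}$$

On $2Q$ put $W_Q(x,t)=\int_{t_Q}^tP(g-b)(x,s)\,ds$, where $t_Q$ is the height of the bottom of $2Q$. Apply (3) in the variables $(x',s)$ to $\Gamma$ and to $\nabla_x\Gamma$. This gives
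$$|W_Q|\le C\theta^2\ell_Q,\qquad|\nabla_xW_Q|\le C\theta .$$
Let $\chi_Q=\varphi_Q/\sum_{Q'}\varphi_{Q'}$ and $U_1=PU+\sum\chi_QW_Q$. Then $U_1$ is Lipschitz, equals $U$ outside $\Omega$, and satisfies
$$|\nabla U_1-(Pg)e_n|\le\kappa+C\theta. \tag{9}$$

**Step 2: realizing the average by one map.** We construct a $(C\theta,\eta^{-C})$-stirring $Y_a$ such that
$$h:=g\circ Y_a-Pg\quad\text{is $C\eta$-flat in }\Omega. \tag{10}$$

Enumerate the Whitney cubes. In (7), replace the random vectors $y_Q$, one at a time, by deterministic functions $\xi_Q(t)$ with values in the unit ball. One replacement changes $\mathbb E[g\circ\Psi]$ only in $2Q$. The change has the form
$$H(z,\xi_Q(t))-\mathbb EH(z,y_Q),\qquad|H|\le1 .$$
It suffices to make the integral of this change over every box $O(\eta\ell_Q^n)$, because each $4Q'$ is affected by at most $C$ replacements.

Rescale $2Q$ to the unit cube. Divide the $t$-interval into $m$ equal parts, and on them let $\xi_Q$ equal independent copies of $y_Q$. For a fixed box, the integral has mean zero and variance at most $4/m$. There are at most $C\eta^{-2n}$ boxes with vertices in the grid of mesh $\eta$. If $m$ is a large multiple of $\eta^{-2n-2}$, Chebyshev's inequality gives a choice for which all these integrals have modulus at most $\eta$. The integral over an arbitrary box is then $O(\eta)$.

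Interpolate $\xi_Q$ linearly on a fraction $\eta$ of each part. This changes the integrals by $O(\eta)$ and makes $\xi_Q$ Lipschitz with constant $2m/\eta$. The map $Y_a$ obtained after all replacements satisfies (10).

**Step 3: shearing the fine oscillations.** We construct a $(C/M,CM^2)$-stirring $Y_b$ and $W\in W_0^{1,2}(\Omega)$ such that $G=\nabla W-(h\circ Y_b)e_n$ satisfies
$$\int_Q|G|^2\le C|Q|/M\quad\text{for every Whitney cube }Q. \tag{11}$$

Rescale $Q$ to $(0,1)^n$ and cut it into slabs of height $\tau=M^{-3}$. We treat each slab separately, so consider $\Sigma=(0,1)^{n-1}\times(0,\tau)$. Choose $\chi\in C_c^\infty(\Sigma)$ with $0\le\chi\le1$ and
$$|\Sigma\cap\{\chi\ne1\}|\le C|\Sigma|/M,\qquad|\nabla_x\chi|\le CM,\qquad|\partial_t\chi|\le CM^4 .$$
For any $v\in\mathbb R^{n-1}$ with $|v|\le M$, the map $Y_b(z)=(x+\chi(z)tv,t)$ obeys the stated bounds. We now choose $v$.

Partition $\Sigma$ into cubes of side $M^{-6}$. Subtract from $h$ its mean on each of them, and extend the result by zero outside $\Sigma$. Call this function $\tilde h$. By (10), $|\tilde h-h|\le C/M$ on $\Sigma$. By Poincaré's inequality, $\|\tilde h\|_{\dot H^{-1}}\le CM^{-6}|\Sigma|^{1/2}$.

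Put $h_v(x,t)=\tilde h(x+tv,t)$ and $W_v=\Delta^{-1}\partial_th_v$. Then
$$\|W_v\|_2\le\|h_v\|_{\dot H^{-1}}\le CM^{-5}|\Sigma|^{1/2}.$$
With $\mathcal F$ the unitary Fourier transform,
$$\|\nabla W_v-h_ve_n\|_2^2=\int\frac{|k|^2}{|k|^2+(s+v\cdot k)^2}\,|\mathcal F\tilde h(k,s)|^2\,dk\,ds .$$
For $k\ne0$, the multiplier has integral $\pi$ along every line in $v$-space parallel to $k$. Its mean over $|v|\le M$ is therefore at most $C/M$. (This is the mechanism of velocity averaging [GLPS].) Choose $v$ with $\|\nabla W_v-h_ve_n\|_2^2\le C|\Sigma|/M$, and put $W=\chi W_v$. On $\Sigma$,
$$G=\chi(\nabla W_v-h_ve_n)+W_v\nabla\chi+(\chi h_v-h\circ Y_b)e_n .$$
The last term is bounded, and it is $O(1/M)$ where $\chi=1$. So each term has squared $L^2$ norm at most $C|\Sigma|/M$. This proves (11).

**Step 4: the new exceptional set.** Put $Y=Y_a\circ Y_b$ and $U_2=U_1+W$. By (6), $Y$ is a $(C\theta,\sigma^{-C})$-stirring. By (8), $|(Pg)\circ Y_b-Pg|\le C/(\theta M)\le C\theta$. Hence (9) gives
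$$|\nabla U_2-(g\circ Y)e_n-G|\le\kappa+C\theta. \tag{12}$$

The field $G$ vanishes outside $\Omega$, and $|G|$ has mean at most $C\sigma^{n+2}$ on each Whitney cube. Let $\mathcal M$ be the centred maximal operator, and put
$$\Omega'=\{\mathcal M|G|>\sigma^{n+1}\}.$$
If $z\notin\Omega$, every Whitney cube meeting $B(z,r)$ lies in $B(z,Cr)$. So $\mathcal M|G|(z)\le C\sigma^{n+2}$, and thus $\Omega'\subset\Omega$. The weak type inequality gives $|\Omega'|\le C\sigma|\Omega|\le|\Omega|/2$.

Write $S=S_\sigma^{\Omega'}$. Outside $\Omega'$ we have $S|G|=|G|\le\sigma^{n+1}$. For $z\in\Omega'$, let $z'$ be a nearest point outside $\Omega'$. Then
$$S|G|(z)\le C\sigma^{-n}\mathcal M|G|(z')\le C\sigma .$$
By (5) and (12), $U'=SU_2$ has the required properties. ∎

## 4. Approximate solutions at polynomial cost

Let $D=(-\frac12,\frac12)^n$ and $\delta=\delta_D$. Let $\mathrm{BL}(K)$ be the set of $K$-bi-Lipschitz homeomorphisms of $\mathbb R^n$ that equal the identity outside $D$. Call a locally Lipschitz function $\beta$ on $D$ **$K$-tame** if
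$$K^{-1}\le\beta\le K,\qquad|\nabla\beta|\le K/\delta .$$
The parameters $K$ and $L$ below are large.

**Lemma 3.** *Let $\beta$ be $K$-tame and let $e$ be a unit vector. Let $U$ be $K$-Lipschitz and vanish outside $D$, with $\beta+\partial_eU\ge1/K$ in $D$. Then some $V\in\mathrm{BL}(K^C)$ satisfies*
$$(\beta\circ V)JV=\beta+\partial_eU .$$

*Proof.* Use orthonormal coordinates $(x,t)$ with $t$ in direction $e$. Define $V(x,t)=(x,T(x,t))$ by
$$\int_t^T\beta(x,s)\,ds=U(x,t).$$
On each chord of $D$, the function $T$ is an increasing bijection with $K^{-2}\le\partial_tT\le2K^2$. It is locally Lipschitz in $D$, and $|T-t|\le K^2\delta$.

Since $\delta$ is concave along the chord, $\delta\ge K^{-2}\delta(z)$ between $z$ and $V(z)$. Therefore the identity
$$\beta(x,T)\nabla_xT=\nabla_xU-\int_t^T\nabla_x\beta(x,s)\,ds$$
gives $|\nabla_xT|\le K^C$. The triangular form of $\nabla V$ gives the bound for $V^{-1}$. Differentiating in $t$ gives the equation. ∎

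The next lemma is a quantitative form of Moser's localization argument [Mo].

**Lemma 4.** *If $\beta$ is $K$-tame and $\int_D\beta=1$, then some $\Phi\in\mathrm{BL}(K^C)$ satisfies $J\Phi=(1+O(1/K))\beta$.*

*Proof.* Write $\beta_0\sim\beta_1$ if $(\beta_0\circ V)JV=(1+O(1/K))\beta_1$ for some $V\in\mathrm{BL}(K^C)$. This relation is symmetric and transitive up to a change of constants. We use it only boundedly many times.

Using a fixed finite partition of unity, write $\beta=K^{-1}+\sum p_i$. Here $0\le p_i\le K$, $|\nabla p_i|\le CK/\delta$, and $p_i$ is supported in a ball $B(z_i,1/8)$ with $z_i\in\overline D$. We first move each $p=p_i$ away from the boundary.

Choose orthonormal coordinates in which $z_i=(0,t_i)$ with $t_i\le0$. Then $p$ vanishes unless $|x|<1/8$ and $t<1/8$. For $|x|\le1/8$, the lower endpoint $t_-(x)$ of the chord of $D$ is $C$-Lipschitz. By concavity, $\delta\approx t-t_-(x)$ for $t_-(x)<t\le1/4$. In this region put
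$$A(x,t)=\int_{K^{-3}(t-t_-(x))}^{t-t_-(x)}p(x,t_-(x)+s)\,ds .$$
Then
$$0\le A\le CK\delta,\qquad|\nabla A|\le CK\log K,\qquad\partial_tA=p+O(K^{-2}).$$

Let $\gamma(t)$ be smooth and nonincreasing, equal to $1$ for $t\le1/8$ and to $0$ for $t\ge1/4$. Put $U=-\gamma A$, extended by zero. Then
$$p+\partial_tU=-\gamma'A+O(K^{-2}).$$
The function $-\gamma'A$ is nonnegative, $K^C$-Lipschitz and supported in $[-\frac13,\frac13]^n$. Apply Lemma 3 to replace the $p_i$ one at a time. All intermediate densities are $K^C$-tame and at least $1/K$. So $\beta\sim K^{-1}+\tilde p$, where $\tilde p\ge0$ is $K^C$-Lipschitz and supported in $[-\frac13,\frac13]^n$.

Fix a smooth probability density $\zeta_0$ supported in $[-\frac13,\frac13]$. For $j=1,\dots,n$ in turn, replace $\tilde p$ by $\zeta_0(z^j)\int\tilde p\,dz^j$, where $z^j$ is the $j$th standard coordinate. Each change is $\partial_jU$ for a $K^C$-Lipschitz $U$ supported in $D$, so Lemma 3 applies.

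We arrive at $K^{-1}+a\zeta$, where $\zeta=\prod_j\zeta_0(z^j)$. Comparing integrals gives $a=1+O(1/K)$. Hence $\beta\sim K^{-1}+\zeta$. The same holds for the constant density $1$, so $1\sim\beta$. ∎

**Proposition 5.** *If $L^{-1}\le f\le L$ and $\int_Df=1$, then some $\phi\in\mathrm{BL}(L^C)$ satisfies $|J\phi/f-1|\le1/L$ in $D$, outside a set of measure at most $e^{-L}$.*

*Proof.* Put
$$\varepsilon=L^{-4},\qquad\theta_0=\varepsilon,\qquad\theta_j=\varepsilon^{2n+2}j^{-2}\ \ (j\ge1),\qquad\sigma_j=\theta_j^{2n+1}.$$
Let $\bar f=S^D_{\sigma_0}f$ and $g_0=(f-\bar f)/L$, extended by zero. By (4), $g_0$ is $\sigma_0$-flat in $\Omega_0=D$.

Start with $b_0=U_0=0$ and apply Lemma 2 repeatedly, with $(\theta,\sigma)=(\theta_j,\sigma_{j+1})$. Step $j$ produces $Y_j$, $\Omega_{j+1}$ and $U_{j+1}$. We then put
$$g_{j+1}=g_j\circ Y_j,\qquad b_{j+1}=S^{\Omega_{j+1}}_{\sigma_{j+1}}g_{j+1}.$$
By (4), and since $\sum\theta_j\le C\varepsilon$, the hypotheses persist. After $m$ steps, $U_m$ vanishes outside $D$ and
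$$|\Omega_m|\le2^{-m},\qquad|\nabla U_m-b_me_n|\le C\varepsilon. \tag{13}$$
Write $Y'=Y_1\circ\dots\circ Y_{m-1}$ and $Y=Y_0\circ Y'$. By (6), $Y$ is a $(C\varepsilon,(mL)^C)$-stirring of $D$, and $Y'$ moves each point horizontally by at most $C\varepsilon^{2n+2}\delta$.

Put $\beta=\bar f\circ Y_0$. By (5), $\beta$ is $L^{C_1}$-tame with $C_1$ independent of $m$, and $|\nabla_x\beta|\le CL/(\sigma_0\delta)$. By change of variables, $\int_D\beta=1+O(\varepsilon)$. The bound on $\nabla_x\beta$ gives
$$Lg_m=f\circ Y-\beta\circ Y'=f\circ Y-\beta+O(L\varepsilon).$$

Take $m=\lceil L^{C_1+4}\rceil$ and write $S=S^{\Omega_m}_{\sigma_m}$. Since $\sigma_m\le1/m$, we have $|S\beta-\beta|\le C\varepsilon$. So (13) yields
$$\beta+L\partial_tU_m=S(f\circ Y)+O(L^{-3}).$$
The right side is at least $1/(2L)$ throughout $D$. Outside $\Omega_m$ it equals $(1+O(L^{-2}))f\circ Y$.

Take $K$ to be a large fixed power of $L$. Let $V$ be given by Lemma 3 for $\beta$ and $LU_m$, and let $\Phi$ be given by Lemma 4 for $\beta/\int\beta$. Then $\phi=\Phi\circ V\circ Y^{-1}$ belongs to $\mathrm{BL}(L^C)$. It satisfies $J\phi=(1+O(L^{-2}))f$ outside $Y(\Omega_m)$, a set of measure at most $2^{1-m}\le e^{-L}$. ∎

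**Proposition 6.** *There is $C_2$ such that, if $L^{-1}\le r\le L$ and $\int_Dr=1$, then some $\phi\in\mathrm{BL}(L^{C_2})$ satisfies*
$$\|J\phi-r\|_{L^1(D)}\le e^{-L},\qquad\big|\{|\nabla\phi-I|>1/L\}\big|\le L^{C_2}\|r-1\|_{L^1(D)} .$$

*Proof.* Put $K=L^{10}$. Let $Q_i$ be the maximal dyadic cells of $D$, possibly $D$ itself, on which the mean of $|r-1|$ exceeds $1/K$. Then $\sum|Q_i|\le K\|r-1\|_1$. The mean $r_i$ of $r$ on $Q_i$ is $1+O(1/K)$, and $|r-1|\le1/K$ outside these cubes.

On each $Q_i$, rescaled, apply Proposition 5 with parameter $K$ to $r/r_i$. Use the identity elsewhere. This gives $\phi_1\in\mathrm{BL}(K^C)$. The density $\tilde r=(r/J\phi_1)\circ\phi_1^{-1}$ has integral one and is at most $K^C$. It equals $1+O(1/K)$ outside a set $Z$ with $|Z|\le K^Ce^{-K}$.

Let $h$ be $(\tilde r-1)1_{D\setminus Z}$ minus its mean. Then $|h|\le C/K$ and $\|\tilde r-1-h\|_1\le K^Ce^{-K}$. Lemma 1 with $w=\mathrm{id}$ gives $\phi_2=\mathrm{id}+\psi$ with
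$$|\nabla\psi|\le1/L,\qquad\|J\phi_2-1-h\|_1\le\exp(-cL^{5/4}).$$
Put $\phi=\phi_2\circ\phi_1$. Then $\|J\phi-r\|_1=\|J\phi_2-\tilde r\|_1\le e^{-L}$. Outside $\bigcup Q_i$ we have $\nabla\phi=\nabla\phi_2$. ∎

## 5. Proofs of Theorem A and Corollary B

### Theorem A on the cube

Fix a large $B\ge2nC_2+1$ and put $L_{k+1}=L_k^B$.

* In case (a), take $L_0=\Lambda^B$ and $f_k=f$.
* In case (b), take $L_0$ large depending on $f$, and let $f_k$ be $\min(f,\frac12L_k^{1/2})$ divided by its integral. Then $\|f_k-f\|_1\le C(f,p)L_k^{(1-p)/2}$.

In both cases $L_k^{-1/2}\le f_k\le L_k^{1/2}$.

Let $u_0=\mathrm{id}$. Given $u_k\in\mathrm{BL}(L_k^{1/(2n)})$, apply Proposition 6 with $L=L_k$ to $r=(f_k/Ju_k)\circ u_k^{-1}$. Call the resulting map $\phi_k$, and put $u_{k+1}=\phi_k\circ u_k$. Our choice of $B$ gives $u_{k+1}\in\mathrm{BL}(L_{k+1}^{1/(2n)})$. By change of variables,
$$\|Ju_{k+1}-f_k\|_1\le e^{-L_k},\qquad\|r-1\|_1=\|f_k-Ju_k\|_1 .$$

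Put $E_0=D$, and $E_k=u_k^{-1}\{|\nabla\phi_k-I|>1/L_k\}$ for $k\ge1$. Then
$$|E_k|\le L_k^{C_2+1}\big(e^{-L_{k-1}}+\|f_k-f_{k-1}\|_1\big)\qquad(k\ge1).$$
For $z\in D$, consider the last $k<m$ with $z\in E_k$. In the chain rule for $\nabla u_m(z)$, each later factor $\nabla\phi_j$ is within $1/L_j$ of $I$. Hence
$$N_m:=|\nabla u_m|+|(\nabla u_m)^{-1}|\le C\sum_kL_{k+1}1_{E_k}.$$

In case (a) this gives, uniformly in $m$,
$$\|N_m\|_q\le CL_1+\sum_kL_k^Ce^{-L_k/q}\le(q\Lambda)^{C'} .$$
In case (b) there is an additional term bounded by $C(f,p)\sum_kL_k^{C-(p-1)/(2q)}$. It is finite for $1\le q\le p/C'$ if $C'$ is large. For the inverse maps, change of variables gives
$$\int_D|\nabla(u_m^{-1})|^q\le\int_DN_m^{q+n}.$$

So $u_m$ and $u_m^{-1}$ obey the claimed Sobolev bounds uniformly in $m$, including some exponent greater than $n$. Along a subsequence they converge uniformly to mutually inverse homeomorphisms $u$ and $u^{-1}$ with the same bounds. Since $Ju_m\to f$ in $L^1$, (F1) gives $Ju=f$.

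### Theorem A on Lipschitz domains

Let $\phi,\psi$ be homeomorphisms fixing $\partial D$, with $\phi^{\pm1},\psi^{\pm1}\in W^{1,q}$ and $q\ge2n$. Then
$$\int|\nabla\phi|^{q/2}\circ\psi\le\|\nabla\phi\|_q^{q/2}\,\|J(\psi^{-1})\|_2 .$$
By smooth approximation of $\phi$ and Hölder's inequality, $\phi\circ\psi\in W^{1,q/3}$, with norm bounded polynomially by the given norms. So boundedly many compositions only change the constant $C$ in Theorem A.

Say that $\phi$ *carries* $f_0$ to $f_1$ if $(f_1\circ\phi)J\phi=f_0$. Consider two densities of equal mass on a bi-Lipschitz image of a cube, both satisfying the bounds in (a) or both those in (b). Two applications of the cube case give a map that fixes the boundary and carries one to the other.

Write $D=D_1\cup\dots\cup D_N$, where the $D_i$ are bi-Lipschitz images of open cubes. Since $D$ is connected, we can order them so that for each $i<N$ there is a ball $B_i\subset D_i\cap D_j$ for some $j>i$. Choose also a ball $B_N\subset D_N$.

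Let $a=\operatorname{ess\,inf}f\le1$. For $i=1,\dots,N$, carry the current density on $D_i$ to $a+m_i1_{B_i}$, where $m_i\ge0$ is determined by the mass. At the end the density on $D$ is $a+m_N1_{B_N}$. The same procedure, with the same $a$, carries the density $1$ to the same final density. Compose the first map with the inverse of the second. ∎

### Corollary B

We follow McMullen's passage from densities to nets [Mc]. Let $f=1/|V_x|$ on the Voronoi cell $V_x$ of $x\in X$. Let $A_0=B(0,1)$ and $A_k=\{2^{k-1}<|z|<2^k\}$, and let $m_k$ be the mean of $f$ on $A_k$.

Apply Theorem A(a) to $f/m_k$ on each rescaled $A_k$, and glue the solutions. Then compose with the radial bi-Lipschitz map whose Jacobian is $m_k$ on $A_k$. We obtain a homeomorphism $u$ of $\mathbb R^n$ with $Ju=f$ and
$$\|\nabla(u^{\pm1})\|_{L^q(B(0,R))}\le Kq^CR^{n/q}\qquad(R\ge1).$$
Morrey's inequality with $q=2n+\log(4R/|x-y|)$ gives (2) for $u^{\pm1}$ and $R\ge1$.

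The sets $u(V_x)$ and the unit cubes centred on $\mathbb Z^n$ form two locally finite tilings by bounded sets of volume one. Hall's marriage theorem gives a bijection $F$ such that $u(V_x)$ meets the cube centred at $F(x)$. The Voronoi cells and the cubes have uniformly bounded diameters, and both nets are separated. So (2) passes to $F^{\pm1}$ after increasing $K$. ∎

## 6. Proof of Theorem C

For an open set $\Omega$ of finite measure, let $\mathcal A(\Omega)$ be the set of functions $h$ such that
$$|h|\le1_\Omega,\qquad h=\operatorname{div}R\ \text{ in }\mathcal D'(\mathbb R^n)\ \text{ for some field with }|R|\le\delta_\Omega .$$
This set is convex and symmetric, and it increases with $\Omega$. By (F2) we have:

**(∗)** Let $T_i\subset\Omega$ be balls or simplices of uniformly bounded shape and bounded overlap. If $|a_i|\le1_{T_i}$ and $\int a_i=0$, then $\sum a_i\in C\mathcal A(\Omega)$.

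We work with $Ju-Jv$. The idea is to add the same large folding map to both $u$ and $v$. Its leading contribution cancels, and the equation becomes perturbative.

**Lemma 7.** *Let $K$ be large, let $u,v:\mathbb R^n\to\mathbb R^n$ be $1$-Lipschitz, and let $h\in2\mathcal A(\Omega)$. Then there are $K$-Lipschitz maps $u',v'$, equal to $u,v$ outside $\Omega$, and an open set $E$ with $|E|\le C\exp(-cK^{1/8})|\Omega|$, such that*
$$Ju-Jv+h-(Ju'-Jv')\in K^n\mathcal A(E).$$

*Proof.* **Step 1: the folding map.** Call a $k$-face of a Whitney cube minimal if it contains no smaller $k$-face of a Whitney cube. The minimal faces form a cell complex. Triangulate them in order of increasing dimension, by coning from their centres. The resulting $n$-simplices $T$ fall into finitely many similarity classes, and their diameters satisfy $\ell_T\approx\delta_\Omega$ on $T$. For each $k=0,\dots,n$, exactly one vertex of $T$ is the centre of a minimal $k$-face.

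Let $a_0,\dots,a_n$ be the vertices of a regular simplex centred at $0$. At the centre $z$ of a minimal $k$-face put $\phi(z)=\delta_\Omega(z)a_k$. Extend $\phi$ affinely on each simplex, and by zero outside $\Omega$.

The points $\lambda_ka_k$ are affinely independent whenever all $\lambda_k>0$. By compactness,
$$|\nabla\phi|+|(\nabla\phi)^{-1}|\le C\ \text{ in }\Omega,\qquad|\phi|\le C\delta_\Omega .$$
Multiply $\phi$ by a dimensional constant so that it is $\frac12$-Lipschitz.

Put $\tilde u=u+K\phi$, $v'=v+K\phi$ and $\tilde h=Ju-Jv+h-(J\tilde u-Jv')$. Expand by multilinearity. The terms $K^nJ\phi$ cancel. By (F1), each mixed term has the form $K^j\operatorname{div}(\phi^iB)$, with $j\le n-1$ and $B$ a bounded divergence-free field. Hence $\tilde h\in CK^{n-1}\mathcal A(\Omega)$.

**Step 2: removing the integrals over simplices.** Write $\tilde h=\operatorname{div}R$ with $|R|\le CK^{n-1}\delta_\Omega$. Mollify $R$, take its fluxes through the $(n-1)$-faces $F$ of the simplices, and pass to a diagonal subsequence. This gives numbers $m_{T,F}$ with
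$$\int_T\tilde h=\sum_{F\subset\partial T}m_{T,F},\qquad m_{T,F}=-m_{T',F},\qquad|m_{T,F}|\le CK^{n-1}\ell_T^n ,$$
where $T,T'$ are the two simplices sharing $F$.

Let $z_F$ be the barycentre of $F$ and put $\beta_F(z)=(c\operatorname{diam}F-|z-z_F|)_+$. For small $c$, these functions have disjoint supports, and $\operatorname{supp}\beta_F\subset T\cup F\cup T'$. Let $\nu$ be the outer normal of $T$ on $F$. Let $a$ be the unit vector in the direction of $(\operatorname{cof}\nabla\phi|_T)\nu$. The determinant is affine in rank-one directions, so
$$J(\tilde u+s\beta_Fa)-J\tilde u=s\,a\cdot(\operatorname{cof}\nabla\tilde u)\nabla\beta_F .$$
Moreover,
$$\int_Ta\cdot(\operatorname{cof}\nabla\tilde u)\nabla\beta_F=K^{n-1}|(\operatorname{cof}\nabla\phi|_T)\nu|\int_F\beta_F+O(K^{n-2}\ell_T^n)\ge cK^{n-1}\ell_T^n .$$
By (F1), the integral over $T'$ is its negative. So some $|s|\le C$ changes the integrals of the Jacobian over $T$ and $T'$ by exactly $m_{T,F}$ and $m_{T',F}$.

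Make this change at every face, and call the result $\hat u$. Then $|\nabla\hat u-K\nabla\phi|\le C$. The function $\hat h=\tilde h+J\tilde u-J\hat u$ is $O(K^{n-1})$ and has integral zero on every simplex.

**Step 3: solving on each simplex.** After affine changes of variables in the source and the target, Lemma 1 applies to $\hat u$ and $\hat h$ on each $T$, with $\varepsilon=C/K$. We obtain $u'=\hat u+\psi$, where $|\nabla\psi|\le CK^{1/2}$ and $\psi$ vanishes on all faces and outside $\Omega$. Both $u'$ and $v'$ are $K$-Lipschitz.

The error in the statement equals $J\hat u+\hat h-Ju'$, which is $O(K^{n-1/2})$. It is supported on disjoint subsimplices of total measure at most $C\exp(-cK^{1/8})|\Omega|$, and it has integral zero on each. Let $E$ be the union of their interiors, and apply (∗). ∎

*Proof of Theorem C.* By density, weak compactness and (F1), we may assume that $f\in C_c^\infty$ and $\int f=0$. Let $f^*$ be the grand maximal function of $f$, so that $\|f^*\|_p\le C(n,p)\|f\|_{\mathcal H^p}$.

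The atomic decomposition [St, Ch. III, §2] gives $f=\sum_{j\in\mathbb Z}\sum_ia_{j,i}$ with $\int a_{j,i}=0$ and $|a_{j,i}|\le C2^j$. For fixed $j$, the $a_{j,i}$ are supported in balls of bounded overlap contained in $\{f^*>2^j\}$.

Fix $K=K(n,p)$ so large that $|E|\le\frac12K^{-np}|\Omega|$ in Lemma 7. Grouping consecutive levels $j$ and using (∗), we obtain open sets $O_k$ with
$$f=\sum_{k\in\mathbb Z}f_k,\qquad f_k\in K^{nk}\mathcal A(O_k),\qquad\sum_kK^{npk}|O_k|\le C(n,p)\|f\|_{\mathcal H^p}^p .$$

Fix $k_0\in\mathbb Z$. For $k\ge k_0$ we construct $K^k$-Lipschitz maps $u_k,v_k$ and open sets $E_k$ such that
$$e_k:=\sum_{k_0\le j<k}f_j-(Ju_k-Jv_k)\in K^{nk}\mathcal A(E_k).$$
Start with $u_{k_0}=v_{k_0}=0$ and $E_{k_0}=\emptyset$. For the inductive step, apply Lemma 7 on $\Omega_k=O_k\cup E_k$ to $K^{-k}u_k$, $K^{-k}v_k$ and $K^{-nk}(e_k+f_k)$, and scale back. Since $|E_{k+1}|\le\frac12K^{-np}|\Omega_k|$,
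$$\sum_{k\ge k_0}K^{npk}|\Omega_k|\le2\sum_kK^{npk}|O_k| .$$
In particular, $e_k\to0$ in $L^p$. Step $j$ changes the maps only in $\Omega_j$, so
$$\int|\nabla u_k|^{np}+|\nabla v_k|^{np}\le2\sum_{j\ge k_0}K^{np(j+1)}|\Omega_j|\le C(n,p)\|f\|_{\mathcal H^p}^p .$$

Subtract constants and take weak limits, first as $k\to\infty$ and then as $k_0\to-\infty$. By (F1), the limits satisfy $Ju-Jv=f$ with the required bound. Finally, change the sign of one component of $v$. ∎
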